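\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}

\renewcommand{\subsection}[1]{\vspace{3mm}\refstepcounter{subsection}\noindent{\bf \thesubsection. #1.} }
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Char}{\operatorname{Char}}
\newcommand{\Osh}{\mathcal{O}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}

\title{Characteristic sets of linear rank inequalities}
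\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how the linear inequalities among the dimensions of sums of subspaces depend on the ground field. Our main result determines the sets of characteristics in which such an inequality can be valid. They are the finite sets of primes, and the sets which contain $0$ and omit a recursively enumerable set of primes. In particular, some inequality holds over the complex numbers and fails over every finite field. As an application we prove that, over any field, the validity of linear rank inequalities is undecidable. Using Bogomolov's inequality and the Frobenius morphism, we also show that an inequality valid in characteristic zero can fail in every characteristic $p$ by a margin independent of $p$. Finally, we give an explicit example in terms of matrices.
\end{abstract}

\maketitle

\section{Introduction}

Let $\U=(U_1,\dots,U_m)$ be an arrangement of subspaces in a finite dimensional vector space over a field $\KK$, and put $U_I:=\sum_{i\in I}U_i$. Inequalities of the form
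\begin{equation}\label{lri}
\lambda(\U):=\sum_{I\subseteq\{1,\dots,m\}}\lambda_I\dim U_I\geq 0,\qquad \lambda_I\in\ZZ,
\end{equation}
which hold for all $\U$ are called \emph{linear rank inequalities}. They are of interest because they obstruct the representation of matroids and bound the rates of linear codes. We begin by recalling what is known about their dependence on $\KK$.

The first inequality which does not follow from monotonicity and submodularity is due to A.W. Ingleton \cite{Ing}. Later, R. Kinser found an infinite family \cite{Kin}, and R. Dougherty, C. Freiling and K. Zeger determined all inequalities for $m=5$ \cite{DFZ1}. All of these hold over every field. Inequalities which distinguish characteristic $2$ from the other characteristics were found by A. Blasiak, R. Kleinberg and E. Lubetzky \cite{BKL}, and characteristic $3$ was treated in \cite{DFZ2}. More generally, N. Das and B.K. Rai \cite{DR} and V. Pe\~na and H. Sarria \cite{PS} realized every finite and every cofinite set of primes.

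For a single matroid there are no other possibilities. By work of R. Rado \cite{Rado} and P. V\'amos \cite{Vam}, the characteristics in which a matroid is representable form either a finite set of primes or a cofinite set containing $0$. The proof that all such sets occur was completed by J. Kahn \cite{Kahn}. V\'amos's theorem is a form of the Lefschetz principle. It does not apply to \eqref{lri}, because there the ambient dimension is unbounded.

The earlier work closest to ours is that of L. K\"uhne, R. Pendavingh and G. Yashfe. They used the Weyl relation to construct a matroid which has multilinear representations in infinitely many positive characteristics but has none in characteristic zero \cite{KPY}. In addition, K\"uhne and Yashfe proved that exact and approximate multilinear representability are undecidable \cite{KY1}, \cite{KY2}. These results concern \emph{conditional} statements, in which certain incidences are assumed to hold, exactly or in the limit. To obtain an inequality \eqref{lri} one has to show that the conclusion fails by at most a fixed multiple of the amount by which the assumptions fail. For the Weyl relation this is false, see \S\ref{weyl}.

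In this paper we construct systems of matrix equations for which such linear estimates do hold.

\subsection{Main problems}
Let $\Char(\lambda)$ denote the set of characteristics of the fields over which \eqref{lri} is valid. For $p$ zero or prime, let $\mathcal{C}_m(p)$ denote the closure of the set of functions
$$I\mapsto \dim U_I/\dim(U_1+\dots+U_m)$$
determined by the nonzero arrangements in characteristic $p$.

\begin{problem}\label{problem}\leavevmode
\begin{enumerate}
\item Which sets have the form $\Char(\lambda)$? For instance, must an inequality which is valid in characteristic zero be valid in all large characteristics?
\item Is there an algorithm which decides whether \eqref{lri} is valid over a given field?
\item Do the sets $\mathcal{C}_m(p)$ converge to $\mathcal{C}_m(0)$ as $p\to\infty$?
\end{enumerate}
\end{problem}

\subsection{Summary of results and organization of paper}
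Theorem \ref{main} is our main result and solves Problem \ref{problem} (a). It shows that $\Char(\lambda)$ is subject only to the restrictions imposed by specialization and by computability. For example, there is an inequality which is valid only in characteristic zero, and there is one which fails exactly at the twin primes.

Corollary \ref{undecidable} gives a negative answer to Problem \ref{problem} (b). One consequence is that no effective system of rules derives all of the inequalities which are valid over every field. Compare \cite{DFZ1} and \cite{BGILPS}, where the scope of the common information rule is investigated. Both results are deduced from Theorem \ref{machine}, which concerns counter machines.

Theorem \ref{margin} gives a negative answer to Problem \ref{problem} (c). Its proof is geometric and is independent of Theorem \ref{machine}.

We state these results in \S\ref{statements}. In \S\ref{transfer:section} we pass from matrices to subspaces, and in \S\ref{surfaces} we prove an estimate for sheaves on certain surfaces. The proofs are completed in \S\ref{proofs}, and \S\ref{examples} contains two examples. We make no attempt to minimize the number $m$ of subspaces.

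\subsection{Other notation and conventions}
We write $[\mathsf{P}]$ for $1$ or $0$ according as the statement $\mathsf{P}$ is true or false. A \emph{linear form} is an expression $\lambda$ as in \eqref{lri}. The rank of a matrix or of a coherent sheaf is denoted by $\rk$.

\section{Characteristic sets and controlled systems}

\subsection{Specialization}
We first record the standard restrictions on $\Char(\lambda)$.

\begin{proposition}\label{necessary}
The validity of \eqref{lri} depends only on the characteristic of $\KK$. The set of primes not in $\Char(\lambda)$ is recursively enumerable. If $0\notin\Char(\lambda)$, then $\Char(\lambda)$ is finite.
\end{proposition}

\begin{proof}
Suppose that $\lambda(\U)<0$ over $\KK$. The numbers $\dim U_I$ are determined by the vanishing and nonvanishing of finitely many minors. By the Nullstellensatz, the same numbers are realized over a finite extension of the prime field. Restriction of scalars multiplies all of them by the degree of this extension. Thus \eqref{lri} fails over the prime field, and hence over all of its extensions.

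The second assertion follows by enumerating the arrangements over the fields $\FF_p$. The third follows by reducing a counterexample over $\QQ$ modulo $p$.
\end{proof}

\subsection{Systems of matrix equations}
It is easier to work with matrices than with subspaces, so we make the following definitions.

\noindent{\bf Definitions.}
\begin{itemize}
\item A \emph{system} is a finite list $f_1,\dots,f_e$ of polynomials in noncommuting variables, with integer coefficients, together with an element $g$ which is either one of the variables or the constant $1$.
\item Let $M$ assign an $n\times n$ matrix over $\KK$ to each variable. The \emph{defect} of $M$ is $\delta(M):=\sum_j\rk f_j(M)$.
\item The system is \emph{$C$-controlled over $\KK$} if $\rk g(M)\leq C\delta(M)$ for all $n$ and all $M$.
\end{itemize}

\subsection{Counter machines}\label{machines}
A \emph{machine} has $r\geq1$ counters, with contents $c=(c_1,\dots,c_r)\in\NN^r$, and finitely many states. One state $s_0$ is initial and one state is halting. Every non-halting state carries an instruction of one of the following kinds.
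\begin{itemize}
\item Increase $c_i$ by one and pass to a specified state.
\item Decrease $c_i$ by one and pass to a specified state.
\item Perform test $i$, where $0\leq i\leq r$, and pass to one of two specified states according to the answer.
\end{itemize}
For $i\geq 1$, test $i$ asks whether $c_i=0$. Test $0$ asks whether the image of $c_1$ in $\KK$ is zero. We assume that a decrement is reached only from a test which has found that counter nonzero. The \emph{run over $\KK$} is the sequence of configurations $(s(t),c(t))$ starting from $(s_0,0)$.

Machines which do not use test $0$ are the usual register machines. We need two facts about them, see \cite{SS} or \cite[Chapter 11]{Min}. First, it is undecidable whether the run halts. Second, if $S\subseteq\NN$ is recursively enumerable, then there is such a machine which, when started with $c=(a,0,\dots,0)$, halts if and only if $a\in S$.

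\section{Statement of results and outline of their proof}\label{statements}

\subsection{Machines and controlled systems}
In \S\ref{machine:proof} we prove

\begin{theorem}\label{machine}
From a machine with $r$ counters one can compute a system with the following properties over every field $\KK$.
\begin{enumerate}
\item If the run over $\KK$ halts, then $\delta(M)=0$ and $\rk g(M)=1$ for some $M$.
\item If the run over $\KK$ does not halt, then the system is $337r$-controlled over $\KK$.
\end{enumerate}
\end{theorem}

The point of (b) is that the constant is finite, although the number of relations needed to follow the run is not. Simulating step $t$ costs $O(t^2\delta)$ dimensions. We arrange for each step to double the space on which the simulation is correct. Measured at time zero, the total cost is then $O(\delta\sum t^22^{-t})$. A similar contest between exponential growth and polynomial error is used, in the setting of operator algebras, by A. Mehta, W. Slofstra and Y. Zhao \cite{MSZ}.

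\subsection{Statement of main result}
Combining Theorem \ref{machine} with Proposition \ref{transfer}, we obtain

\begin{theorem}\label{main}
Let $\Sigma$ be a set of characteristics. There is a linear form $\lambda$ with $\Char(\lambda)=\Sigma$ if and only if one of the following conditions holds.
\begin{enumerate}
\item The set $\Sigma$ is a finite set of primes.
\item The set $\Sigma$ contains $0$, and the primes not in $\Sigma$ form a recursively enumerable set.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{undecidable}
No algorithm distinguishes the inequalities \eqref{lri} which are valid over every field from those which are valid over no field. For each field $\KK$, the set of inequalities valid over $\KK$ is not recursively enumerable, and neither is the set of inequalities valid over every field.
\end{corollary}

\subsection{Failure by a uniform margin}
The counterexamples produced by Theorem \ref{machine} violate the inequality by $1$, in a space whose dimension grows with $p$. They therefore do not settle Problem \ref{problem} (c). For this we prove

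\begin{theorem}\label{margin}
There is an inequality \eqref{lri} which is valid in characteristic zero and has the following property. For every prime $p$, some arrangement $\U$ over $\FF_p$ satisfies
$$\lambda(\U)\leq-\dim(U_1+\dots+U_m)<0.$$
In particular, for this $m$, the Hausdorff distance from $\mathcal{C}_m(p)$ to $\mathcal{C}_m(0)$ is bounded away from zero.
\end{theorem}

Here the system describes the Ulrich sheaves for a finite morphism $X\to\PP^2$, that is, the sheaves whose direct image is trivial. C. Anghel discovered that Bogomolov's inequality can exclude such sheaves in characteristic zero, see \cite{Ang} and the references there. Proposition \ref{bogomolov} is a linear estimate based on that idea. In characteristic $p$ we obtain approximate solutions from Frobenius direct images, following L. Ma \cite{Ma} and Iyengar-Ma-Walker \cite{IMW}.

\section{From matrices to subspaces}\label{transfer:section}

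We use the constructions of von Staudt, as in \cite{KPY}, but we keep track of the errors.

\begin{proposition}\label{transfer}
From a system one can compute linear forms $\Gamma$ and $\Delta$, and a positive integer $\kappa$, with the following properties over every field.
\begin{enumerate}
\item Every tuple $M$ of $n\times n$ matrices determines an arrangement $\U$, spanning a space of dimension $3n$, with $\Gamma(\U)=\rk g(M)$ and $\Delta(\U)=\delta(M)$.
\item If the system is $C$-controlled over $\KK$, then $\Gamma\leq\kappa(C+1)\Delta$ is valid over $\KK$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write each $f_j$ as $f_j^+-f_j^-$, where $f_j^{\pm}$ have nonnegative coefficients. Introduce a new variable for every sum and every product needed to compute the $f^\pm_j$. Number all of the variables as $z_2,\dots,z_N$, and put $z_0:=0$ and $z_1:=1$. The definitions of the new variables, and the equations $f_j^+=f_j^-$, then take the form
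\begin{equation}\label{simple}
z_l=z_kz_i+z_j,\qquad (i,j,k,l)\in\mathcal{R},
\end{equation}
for a finite list $\mathcal{R}$. We add to $\mathcal{R}$ the trivial equations $(i,0,1,i)$ and $(1,0,i,i)$ for all $i$. Let $\gamma$ be the index with $g=z_\gamma$.

Our arrangements consist of subspaces $P_{ij}$, $Q_k$ and $R$, where $0\leq i,j,k\leq N$. Let $T$ denote the sum of all of them, and put
\begin{align*}
\epsilon(A;B)&:=\dim(A+B)-\dim B,\\
\beta(A,B,D)&:=\dim A+\dim B+\dim D+\dim T-2\dim(A+B+D).
\end{align*}
Then $\beta(A,B,D)$ is the sum of the dimensions of the kernel and the cokernel of $A\oplus B\oplus D\to T$. Define $\Gamma:=\epsilon(P_{\gamma0};P_{00}+R)$ and
\begin{align*}
\Delta:={}&\beta(P_{00},P_{10},R)+\beta(P_{00},Q_0,Q_1)+\sum_k\big(\beta(P_{00},Q_k,R)+\epsilon(Q_k;Q_0+R)\big)\\
&+\sum_{i,j}\big(\beta(P_{ij},Q_0,R)+\epsilon(P_{ij};P_{i0}+R)+\epsilon(P_{ij};P_{0j}+Q_0)\big)\\
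&+\sum_{(i,j,k,l)\in\mathcal{R}}\epsilon(P_{il};P_{0j}+Q_k).
\end{align*}
Every summand of $\Delta$ is nonnegative.

To prove (a), let $M_i$ be the value of $z_i$ computed from $M$, let $V:=\KK^n$, and take
$$P_{ij}=\{(v,M_iv,M_jv)\},\qquad Q_k=\{(0,v,M_kv)\},\qquad R=\{(0,0,v)\}$$
in $V^3$. The first two lines of $\Delta$ vanish. The terms in the last line are $\rk(M_l-M_kM_i-M_j)$, and their sum is $\delta(M)$. Also $\Gamma=\rk M_\gamma$.

To prove (b), fix an arrangement. The implied constants below can be computed from $N$ and $\mathcal{R}$. Call the replacement of a subspace $A$ by $A'$ a \emph{small change} if $A\cap A'$ has codimension $O(\Delta)$ in both. Small changes alter the dimension of every sum by $O(\Delta)$, where $\Delta$ always denotes the original value.

Since $|\dim A+\dim B+\dim D-\dim T|\leq\beta(A,B,D)$, the dimensions of $P_{00}$, $P_{10}$, $Q_0$, $Q_1$ and $R$ agree up to $O(\Delta)$. After small changes, $P_{00}$, $Q_0$ and $R$ are therefore independent and have a common dimension $n$. Their sum has codimension $O(\Delta)$ in $T$. We intersect the other subspaces with it, so that $T=P_{00}\oplus Q_0\oplus R$.

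Each $P_{ij}$ has dimension $n+O(\Delta)$ and meets $Q_0\oplus R$ in dimension $O(\Delta)$. A small change makes it the graph of a map $(a_{ij},b_{ij})\colon P_{00}\to Q_0\oplus R$. Similarly, after intersecting $Q_k$ with $Q_0\oplus R$, a small change makes it the graph of a map $m_k\colon Q_0\to R$. Here $a_{00}$, $b_{00}$ and $m_0$ are zero.

Write $u\equiv u'$ if $\rk(u-u')=O(\Delta)$, and put $a_i:=a_{i0}$ and $b_j:=b_{0j}$. We have
\begin{align*}
\epsilon(P_{ij};P_{i0}+R)&=\rk(a_{ij}-a_i),\\
\epsilon(P_{ij};P_{0j}+Q_0)&=\rk(b_{ij}-b_j),\\
\epsilon(P_{il};P_{0j}+Q_k)&=\rk\big(b_{il}-b_{0j}-m_k(a_{il}-a_{0j})\big).
\end{align*}
Consequently,
\begin{equation}\label{approx}
b_l\equiv m_ka_i+b_j\quad\text{for all }(i,j,k,l)\in\mathcal{R}.
\end{equation}
The first two terms of $\Delta$ have become $2(n-\rk a_1)$ and $2(n-\rk m_1)$. We may thus identify $P_{00}$, $Q_0$ and $R$ with $\KK^n$ in such a way that $a_1\equiv1\equiv m_1$. Applying \eqref{approx} to the trivial equations gives $a_i\equiv b_i\equiv m_i$.

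Hence the matrices $M_0=0$, $M_1=1$ and $M_i=a_i$, for $i\geq2$, satisfy \eqref{simple} up to rank $O(\Delta)$. Let $M$ be the tuple formed by those which correspond to the original variables. Since $\equiv$ respects sums and products, there is a computable $\kappa$ with $\delta(M)\leq\kappa\Delta$ and $\Gamma\leq\rk g(M)+\kappa\Delta$. This proves (b).
\end{proof}

\section{Sheaves on surfaces of large signature}\label{surfaces}

This section is used only in the proof of Theorem \ref{margin}. Let $Y$ be a smooth connected complex projective surface, with canonical class $K$, and let $\pi\colon Y\to\PP^2$ be finite. Put $\Osh_Y(1):=\pi^*\Osh(1)$, let $H$ be its class, and put $d:=H^2$.

\subsection{A bound for global sections}
We need a bound which is linear in the rank.

\begin{lemma}\label{sections}
Let $b\in\NN$, and let $E$ be a torsion free sheaf on $Y$ all of whose subsheaves $G$ satisfy $c_1(G)\cdot H\leq b\rk G$. Then $h^0(E)\leq(b+1)^2\rk E$.
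\end{lemma}

\begin{proof}
We may replace $E$ by the subsheaf generated by its sections. Let $D\in|H|$ be general, so that $D$ is a smooth connected curve and $E|_D$ is locally free. Then $E|_D$ contains a trivial subsheaf of full rank, whose cokernel has length $c_1(E)\cdot H$. Hence
$$h^0(E(-t)|_D)\leq h^0(E|_D)\leq(b+1)\rk E\quad\text{for }t\geq0.$$
The hypothesis gives $h^0(E(-b-1))=0$. The lemma now follows from the restriction sequences for $t=0,\dots,b$.
\end{proof}

\subsection{A consequence of Bogomolov's inequality}
Bogomolov's inequality asserts that a slope semistable torsion free sheaf $F$ on $Y$ satisfies $\operatorname{ch}_2(F)\leq c_1(F)^2/(2\rk F)$, see \cite[Theorem 3.4.1]{HL}.

\begin{proposition}\label{bogomolov}
Suppose that $K^2-8\chi(\Osh_Y)>d$. There is a constant $C_0$ such that
$$\rk\pi_*F\leq C_0\big(\deg\pi_*F+h^1(F(-2))\big)$$
for every coherent sheaf $F$ on $Y$ for which $\pi_*F$ is globally generated.
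\end{proposition}

\begin{proof}
For a sheaf $G$ of positive rank, put $\nu:=c_1(G)/\rk G$ and $\mu(G):=\deg\pi_*G/\rk\pi_*G$. Comparing Hilbert polynomials on $Y$ and on $\PP^2$, we obtain
$$\mu(G)=\frac{(\nu-K/2)\cdot H}{d}-\frac32.$$
Thus $\mu$ defines the usual slope stability. If $G$ is semistable, then the Riemann-Roch theorem, Bogomolov's inequality and the Hodge index theorem give
\begin{align*}
\frac{\chi(G(-2))}{\rk G}&\leq\frac12\Big(\nu-2H-\frac K2\Big)^2-\frac{K^2-8\chi(\Osh_Y)}8\\
&\leq\frac d2\Big(\mu(G)-\frac12\Big)^2-\frac{d+1}8.
\end{align*}
In particular,
\begin{equation}\label{negative}
\chi(G(-2))\leq-\tfrac18\rk G\quad\text{if }0\leq\mu(G)\leq1.
\end{equation}

Use the Harder-Narasimhan filtration to write $0\to F'\to F\to F''\to0$, where $F''$ is torsion free with slopes at most $1$ and the torsion free quotient of $F'$ has slopes greater than $1$. Every quotient of $F$ has globally generated direct image, so the slopes of $F''$ are nonnegative. Since torsion sheaves on $\PP^2$ have nonnegative degree, it follows that
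\begin{equation}\label{small}
\rk\pi_*F'\leq\deg\pi_*F'\leq\deg\pi_*F.
\end{equation}
Applying \eqref{negative} to the factors of $F''$, we also have
$$\tfrac18\rk F''\leq h^1(F''(-2))\leq h^1(F(-2))+h^2(F'(-2)).$$
By Serre duality, $h^2(F'(-2))=h^0(\mathcal{H}om(F',\omega_Y(2)))$. The slopes of this last sheaf are bounded above independently of $F$. Lemma \ref{sections} therefore bounds $h^2(F'(-2))$ by a constant multiple of $\rk F'$. Together with \eqref{small}, this proves the proposition.
\end{proof}

\subsection{A surface of Atiyah and Kodaira}\label{AK}
We now check that a surface of the kind introduced in \cite{Ati} and \cite{Kod} satisfies the hypothesis of Proposition \ref{bogomolov}.

Let $D$ be the hyperelliptic curve $v^2=u^{24}+1$. It has genus $11$, and the involution $\iota(u,v)=(-u,-v)$ has no fixed points. Let $f\colon D'\to D$ be the \'etale cover with group $\mathrm{H}_1(D,\ZZ/2)$, and let $k$ be its degree. The graphs of $f$ and $\iota f$ are disjoint. Their union $B\subseteq D'\times D$ is smooth, and $B^2=-40k$.

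The map $f^*$ vanishes on $\mathrm{H}^1(D,\ZZ/2)$, and the two graphs have the same degrees over each factor. Hence all K\"unneth components of the class of $B$ are even, and $\Osh(B)\cong L^2$ for some line bundle $L$. Let $Y\to D'\times D$ be the associated double cover. If $K_0$ is the canonical class of $D'\times D$, then
$$K^2=2(K_0+L)^2,\qquad\chi(\Osh_Y)=\tfrac14K_0^2+\tfrac12L\cdot(K_0+L).$$
Therefore $K^2-8\chi(\Osh_Y)=-2L^2=20k$.

The function $u$, taken on both factors, defines a finite morphism $\psi\colon Y\to\PP^1\times\PP^1$ of degree $8k$. Let $\pi$ be its composition with $\PP^1\times\PP^1\to\operatorname{Sym}^2\PP^1=\PP^2$. Then $\Osh_Y(1)=\psi^*\Osh(1,1)$ and $d=16k<20k$. All of these objects are defined over a number field.

\section{Proof of results}\label{proofs}

\subsection{Proof of Theorem \ref{machine}}\label{machine:proof}
We first describe the system. Its variables are
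$$E,\quad X,\quad Y,\quad E_s,\quad T_i,\quad D_i,\quad Z_i,\quad A_\alpha,\quad B_{s,\alpha},$$
where $s$ is a state, $1\leq i\leq r$ and $\alpha\in\{0,1\}$. We put $g:=E$ and $Z_0:=1-YX$.

For a non-halting state $s$, let $G_s$ be $T_i$, $D_i$ or $1$ according as $s$ increases $c_i$, decreases $c_i$ or performs a test. Each transition $s\to s'$ has a \emph{guard} $F$. For test $i$, the guard is $Z_i$ on the affirmative branch and $1-Z_i$ on the other branch. For the remaining instructions it is $1$.

We impose the following relations, in which $1\leq h,i\leq r$ and $\alpha,\alpha'\in\{0,1\}$.
\begin{enumerate}[label=(R\arabic*)]
\item Each $A_\alpha$ commutes with $X$, $D_i$ and $Z_i$. If $h\neq i$, then $T_i$ and $D_i$ commute with $D_h$ and $Z_h$.
\item $XT_i=T_i(X+[i=1])$, \ $XD_i=D_i(X-[i=1])$, and $Z_0X=0$.
\item $Z_iT_i=0$, and $D_iT_iE_s=E_s$ for all $s$.
\item $(1-E_{s'})A_\alpha G_sFE_s=0$ for every transition $s\to s'$ with guard $F$.
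\item $B_{s,\alpha'}A_\alpha G_sE_s=[\alpha=\alpha']E_s$ for every non-halting state $s$.
\item $E_{s_0}E=E$, \ $XE=0$, and $Z_iE=E$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{machine}]
To prove (a), suppose that the run halts at time $\tau$. Let $V$ have as a basis the pairs $(c,w)$, where $c\in\{0,\dots,\tau+1\}^r$ and $w$ is a binary word of length at most $\tau$. Let $T_i$ and $D_i$ increase and decrease $c_i$, and let $A_\alpha$ append the letter $\alpha$ to $w$. In each case a result which is out of range is zero.

Let $Z_i$ be the coordinate projection onto the vectors with $c_i=0$. Let $X$ be multiplication by $c_1$. Let $Y$ be multiplication by $c_1^{-1}$ where $c_1\neq0$ in $\KK$, and by zero elsewhere. Let $E$ be the coordinate projection onto $(0,\varnothing)$. Let $E_s$ be the coordinate projection onto the vectors $(c(t),w)$ with $s(t)=s$ and $|w|=t$.

Relations (R1), (R2), (R3) and (R6) are immediate, because $c_i(t)\leq\tau$. If $t<\tau$ and $|w|=t$, then a guard at $s(t)$ fixes $(c(t),w)$ when its transition is the one taken, and kills it otherwise. Moreover,
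$$A_\alpha G_{s(t)}(c(t),w)=(c(t+1),w\alpha).$$
This gives (R4). The vectors on the right are distinct for distinct pairs $(w,\alpha)$, so there exist operators $B_{s,\alpha}$ satisfying (R5). Thus the defect is zero and $\rk E=1$.

To prove (b), suppose that the run is infinite. Let the variables act on a finite dimensional space $V$, with defect $\delta$. Let $V_t\subseteq V$ consist of the vectors $v$ such that
\begin{equation}\label{state}
E_{s(t)}v=v,\qquad Xv=c_1(t)v,
\end{equation}
and
\begin{equation}\label{counter}
\big(Z_h-[j=c_h(t)]\big)D_h^jv=0\quad\text{for }1\leq h\leq r\text{ and }0\leq j\leq c_h(t).
\end{equation}
We claim that
\begin{equation}\label{doubling}
\dim V_{t+1}\geq2\dim V_t-56r(t+1)^2\delta.
\end{equation}

Put $s:=s(t)$, $c:=c(t)$ and $W_\alpha:=A_\alpha G_s$, and let $v\in V_t$. We show that $W_\alpha v\in V_{t+1}$ by using the relations, and we count the uses. One \emph{use} of a relation $f=0$ is an assertion $fUv=0$, where $U$ is an operator independent of $v$. It is a linear condition on $v$ of codimension at most $\delta$.

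Let $F$ be the guard of the transition taken at time $t$. We first check that $Fv=v$. For a test $i\geq1$, this is the case $j=0$ of \eqref{counter}. For test $0$, we have $Z_0v=v$ if $c_1=0$ in $\KK$, while otherwise $Z_0v=c_1^{-1}Z_0Xv=0$. Now (R4) gives $E_{s(t+1)}W_\alpha v=W_\alpha v$. Next, (R1) and (R2) give $XW_\alpha v=c_1(t+1)W_\alpha v$. Finally, (R5) gives
\begin{equation}\label{recover}
B_{s,\alpha'}W_\alpha v=[\alpha=\alpha']v\quad\text{for }\alpha'=0,1.
\end{equation}
So far we have made at most six uses.

It remains to verify \eqref{counter} at time $t+1$. If the instruction does not change $c_h$, then (R1) gives
$$(Z_h-[j=c_h])D_h^jW_\alpha v=W_\alpha(Z_h-[j=c_h])D_h^jv=0.$$
If $G_s=D_h$ and $0\leq j\leq c_h-1$, then
$$(Z_h-[j=c_h-1])D_h^jW_\alpha v=A_\alpha(Z_h-[j+1=c_h])D_h^{j+1}v=0.$$
If $G_s=T_h$, then $Z_hW_\alpha v=A_\alpha Z_hT_hv=0$. In this case $D_hT_hv=v$ by (R3), so for $1\leq j\leq c_h+1$ we have
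$$(Z_h-[j=c_h+1])D_h^jW_\alpha v=A_\alpha(Z_h-[j-1=c_h])D_h^{j-1}v=0.$$
Each of these equations takes at most $2(j+1)$ uses, and $j\leq t+1$.

For the two values of $\alpha$ together, the number of uses is at most
$$2\big(6+2r(t+2)^2\big)\leq28r(t+1)^2.$$
All of them are therefore justified on a subspace $V_t'\subseteq V_t$ of codimension at most $28r(t+1)^2\delta$. The map
$$V_t'\oplus V_t'\to V_{t+1},\qquad(v_0,v_1)\mapsto W_0v_0+W_1v_1,$$
is injective by \eqref{recover}. This proves \eqref{doubling}.

Since $\sum_{t\geq0}(t+1)^22^{-t-1}=6$, we deduce that
$$2^{-t}\dim V\geq2^{-t}\dim V_t\geq\dim V_0-336r\delta$$
for all $t$. Hence $\dim V_0\leq336r\delta$. On the other hand, the relations (R6) all hold on a subspace of $V$ of codimension at most $\delta$, and $E$ maps this subspace into $V_0$. We conclude that $\rk E\leq\dim V_0+\delta\leq337r\delta$.
\end{proof}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{undecidable}}
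Given a machine, apply Proposition \ref{transfer} to the system of Theorem \ref{machine}. This computes an inequality
\begin{equation}\label{halting}
\Gamma\leq\kappa(337r+1)\Delta
\end{equation}
which is valid over $\KK$ if and only if the run over $\KK$ does not halt.

\begin{proof}[Proof of Theorem \ref{main}]
Necessity is Proposition \ref{necessary}.

Suppose that $\Sigma$ is a finite set of primes, with product $a$. Consider the system with the single polynomial $az-1$ and with $g=1$. It is $1$-controlled if $a=0$ in $\KK$. Otherwise it has a solution with $n=1$ and defect zero. Proposition \ref{transfer} thus gives a form with $\Char(\lambda)=\Sigma$.

Suppose that $0\in\Sigma$ and that the set $S$ of primes not in $\Sigma$ is recursively enumerable. Choose a register machine for $S$ as in \S\ref{machines}. Precede it by a loop which increases $c_1$, performs test $0$, and repeats until the answer is affirmative. In characteristic zero this loop never ends. In characteristic $p$ it ends with $c=(p,0,\dots,0)$, so the run halts if and only if $p\in S$. Hence \eqref{halting} is valid exactly in the characteristics which belong to $\Sigma$.
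\end{proof}

\begin{proof}[Proof of Corollary \ref{undecidable}]
For a machine which does not use test $0$, the inequality \eqref{halting} is valid over every field if the run is infinite, and over no field otherwise. The set of such machines with an infinite run is not recursively enumerable.
\end{proof}

\subsection{Proof of Theorem \ref{margin}}
Choose a model of the surface of \S\ref{AK} over a number field, and let $X$ denote this model regarded as a scheme over $\QQ$. We have finite morphisms $\psi\colon X\to\PP^1_\QQ\times\PP^1_\QQ$ and $\pi\colon X\to\PP^2_\QQ$. The components of $X_\CC$ are conjugates of $Y$ and have the same numerical invariants. The estimate in Proposition \ref{bogomolov} is additive over components, so it holds on $X_\CC$.

The ring $S:=\bigoplus_{t\geq0}\mathrm{H}^0(X,\Osh_X(t))$ is a finite module over $P:=\QQ[x_0,x_1,x_2]$. Choose homogeneous module generators $y_1=1,y_2,\dots,y_\ell$, of degrees $d_i$. As an associative $P$-algebra, $S$ is presented by finitely many homogeneous relations $\rho$ of the form
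\begin{equation}\label{presentation}
y_1-1,\qquad y_iy_j-\sum_kc_{ij}^ky_k,\qquad\sum_ib_iy_i,
\end{equation}
with coefficients in $P$. Those of the last kind generate the syzygies of the $y_i$.

Substitute $Y_i:=\sum_{|\alpha|=d_i}z_{i\alpha}x^\alpha$ for $y_i$, where the $z_{i\alpha}$ are noncommuting variables and the $x_j$ are central. The coefficient of each monomial $x^\alpha$ in each $\rho(Y)$ is a polynomial in the $z_{i\alpha}$ with rational coefficients. Choose a positive integer $N$ which clears all of their denominators. We also require that $X$, $\psi$, the sections $y_i$ and the identities \eqref{presentation} extend over $\ZZ[1/N]$, with $X$ smooth and $\psi$ finite. Our system consists of these polynomials, multiplied by $N^2$, together with $g=1$.

\begin{proposition}\label{zero}
There is an integer $C$ such that this system is $C$-controlled over every field of characteristic zero.
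\end{proposition}

\begin{proof}
A finitely generated field of characteristic zero embeds in $\CC$, so we may work over $\CC$. Let the variables act on $V=\CC^n$ with defect $\delta$. The $Y_i$ are then $P$-linear endomorphisms of $V\otimes P$. Let $J\subseteq V\otimes P$ be the sum of the images of all $\rho(Y)$ and all $Y_i\rho(Y)$. Writing $\rho_{ij}$ for the relations of the second kind, we have
$$Y_iY_j\rho(Y)=\sum_kc_{ij}^kY_k\rho(Y)+\rho_{ij}(Y)\rho(Y).$$
Thus $J$ is stable under the $Y_i$, and $(V\otimes P)/J$ is a graded $S_\CC$-module. It defines a sheaf $F$ on $X_\CC$, with an exact sequence
$$0\to\mathcal{J}\to\Osh_{\PP^2}^{\oplus n}\to\pi_*F\to0.$$

The operator $\rho(Y)$ kills every $v\in V$ which is killed by all of its coefficients. Hence $J$ is generated by at most $\sigma:=(\ell+1)\delta$ homogeneous elements. Their degrees are at most some integer $a$ which depends only on \eqref{presentation}. Since $\mathcal{J}(a)$ is globally generated and $\mathrm{H}^2$ is right exact, we obtain
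$$\rk\pi_*F\geq n-\sigma,\qquad\deg\pi_*F\leq a\sigma,$$
and
$$h^1(F(-2))\leq h^2(\mathcal{J}(-2))\leq\binom{a+1}2\sigma.$$
Proposition \ref{bogomolov} now bounds $n$ by a constant multiple of $\delta$.
\end{proof}

\begin{proposition}\label{positive}
For every prime $p$ there are tuples $M$ of $n\times n$ matrices over $\FF_p$, with $n>0$, for which $\delta(M)/n$ is arbitrarily small.
\end{proposition}

\begin{proof}
If $p$ divides $N$, then every tuple has defect zero. Otherwise we reduce all of our data modulo $p$, keeping the same notation. Let $q$ be a large power of $p$, let $\Phi\colon X\to X$ be the $q$th power Frobenius morphism, and put
$$F:=\Phi_*\psi^*\Osh(q,2q).$$
By the projection formula,
$$\mathrm{H}^i(X,F(t))=\mathrm{H}^i\big(X,\psi^*\Osh(t+1,t+2)^{\otimes q}\big).$$
Only finitely many values of $t$ will be used, and our estimates are for $q\to\infty$.

For $t=-1$ and $t=-2$, the line bundle on the right is pulled back from $\PP^1$. The Leray spectral sequence shows that all of its cohomology groups have dimension $O(q)$. For $t\geq0$ it is ample, so its higher cohomology vanishes and
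\begin{equation}\label{hilbert}
h^0(F(t))=(t+1)(t+2)q^2\deg\psi+O(q).
\end{equation}

Let $V:=\mathrm{H}^0(X,F)$, and consider the multiplication maps
$$\phi_t\colon V\otimes P_t\to\mathrm{H}^0(X,F(t)).$$
For $t\geq1$, the Koszul complex of $x_0,x_1,x_2$ shows that the cokernel of $\mathrm{H}^0(F(t-1))^{\oplus3}\to\mathrm{H}^0(F(t))$ has dimension at most
$$3h^1(F(t-2))+h^2(F(t-3))=O(q).$$
By induction, the cokernel of $\phi_t$ has dimension $O(q)$. By \eqref{hilbert}, so does its kernel.

We can therefore choose maps $Y_i\colon V\to V\otimes P_{d_i}$ such that $\phi_{d_i}Y_i$ differs from multiplication by $y_i$ by a map of rank $O(q)$. Extend them $P$-linearly. Then $\phi Y_i-y_i\phi$ has rank $O(q)$ on each $V\otimes P_t$. Since the $y_i$ satisfy \eqref{presentation}, each $\phi\,\rho(Y)$ has rank $O(q)$ on $V$. Our bound on the kernels shows that the same is true of $\rho(Y)$, and hence of each of its coefficients. The coefficients of the $Y_i$ thus form a tuple with defect $O(q)$, whereas $n=2q^2\deg\psi+O(q)$.
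\end{proof}

\begin{proof}[Proof of Theorem \ref{margin}]
Apply Proposition \ref{transfer} to the system above, and put $\lambda:=6(\kappa(C+1)\Delta-\Gamma)$. By Proposition \ref{zero}, the inequality $\lambda\geq0$ is valid in characteristic zero. By Proposition \ref{positive}, over each $\FF_p$ there is a tuple with $n>0$ and $\kappa(C+1)\delta(M)\leq n/2$. The associated arrangement spans a space of dimension $3n$ and satisfies $\lambda(\U)\leq-3n$.
\end{proof}

\section{Examples}\label{examples}

\subsection{An inequality which holds only in characteristic zero}\label{explicit}
When $\Sigma=\{0\}$, the construction of \S\ref{machine:proof} can be made much smaller. Let $X$, $A$ and $B$ be matrices of sizes $n\times n$, $n\times2n$ and $2n\times n$, and put $X':=X\oplus X$. We claim that
\begin{equation}\label{example}
n\leq\rk(X-1)+\rk(XA-AX'-A)+\rk(BA-X')
\end{equation}
holds for all such matrices if and only if $\KK$ has characteristic zero.

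Suppose that $\KK$ has characteristic zero. Let $\delta$ be the sum of the last two ranks, and put $d_t:=\dim\ker(X-t)$. For $t\geq1$, the last two matrices in \eqref{example} vanish on a subspace of $\ker(X'-t)$ of codimension at most $\delta$. On this subspace $BA=t$, so $A$ maps it injectively into $\ker(X-t-1)$. Hence
$$d_{t+1}-\delta\geq2(d_t-\delta).$$
Since $d_t\leq n$ for all $t$, we conclude that $d_1\leq\delta$. This is \eqref{example}.

Suppose instead that $\KK$ has characteristic $p$. Let $V$ have as a basis the binary words $w$ of length less than $p$, and put $Xw:=(|w|+1)w$. Let $A$ send $(w,0)$ to $w0$ and $(0,w)$ to $w1$, where words of length $p$ are zero. Let $B$ send $w0$ to $(Xw,0)$, send $w1$ to $(0,Xw)$, and kill the empty word. Since $X$ vanishes on the words of length $p-1$, we have $\delta=0$. As $d_1=1$, the inequality \eqref{example} fails with $n=2^p-1$.

\subsection{The Weyl relation}\label{weyl}
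Compare \S\ref{explicit} with the system given by $DT-TD-1$ and $g=1$. It has a solution with $n>0$ and defect zero precisely when $\KK$ has positive characteristic. It is nevertheless controlled over no field. Indeed, on the polynomials of degree less than $n$, let $D$ be differentiation and let $T$ be truncated multiplication by the variable. Then $DT-TD-1$ has rank at most one for every $n$. The absence of exact solutions in characteristic zero is therefore not enough to produce a linear rank inequality.

\end{document}
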